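\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[linktocpage]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\Af{\mathbb{A}_f}
\newcommand\AEf{\mathbb{A}_{E,f}}
\newcommand\BB{\mathbb{B}}
\newcommand\CC{\mathbb{C}}
\newcommand\DD{\mathbb{D}}
\newcommand\HH{\mathbb{H}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\NL{\mathrm{NL}}
\newcommand\Or{\mathrm{O}}
\newcommand\SO{\mathrm{SO}}
\newcommand\SL{\mathrm{SL}}
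\newcommand\Hom{\mathrm{Hom}}
\newcommand\Tr{\mathrm{Tr}}
\newcommand\lk{\mathrm{lk}}
\newcommand\Qab{\QQ^{\mathrm{ab}}}

\begin{document}

\title[Algebraic cycles beyond Noether--Lefschetz theory]{Algebraic cycles beyond Noether--Lefschetz theory on moduli spaces of hyperk\"ahler manifolds and lattice polarized K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Noether--Lefschetz conjecture does not extend to higher codimension on moduli spaces of K3 type. The moduli space of quasi-polarized hyperk\"ahler fourfolds of $K3^{[2]}$-type and degree $46k^2$ carries algebraic cycles which are not homologous to any combination of Noether--Lefschetz classes. After adding level structures, this happens for every polarization of $K3^{[m]}$-type or generalized Kummer type, and the number of independent new classes is unbounded. It is also unbounded on moduli spaces of lattice polarized K3 surfaces of dimension $4$ and $8$. The cycles are ball quotients of middle dimension, and we prove that they are not homologous to their Galois conjugates.
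\end{abstract}

\maketitle

\section{Introduction}
Let $L$ be an even lattice of signature $(2,n)$ and put $V=L\otimes\QQ$. Its period domain $\DD$ is one of the two components of
$$\DD^\pm=\{\omega\in\PP(V_\CC)\mid (\omega,\omega)=0,\ (\omega,\bar\omega)>0\}.$$
Let $\Or^+(L)$ be the group of isometries preserving $\DD$, let $\Gamma\subset\Or^+(L)$ have finite index, and put $X=\Gamma\backslash\DD$. Through the Torelli theorems, the moduli spaces of quasi-polarized K3 surfaces, lattice polarized K3 surfaces and quasi-polarized hyperk\"ahler manifolds are of this form. By such a moduli space we always mean the whole arithmetic quotient.

A negative definite subspace $T\subset V$ defines a \emph{Noether--Lefschetz (NL) cycle} $Z(T)\subset X$, the image of $\DD\cap\PP(T_\CC^\perp)$. Along it the Picard number jumps by at least $\dim T$. Write $\lambda$ for the first Chern class of the Hodge line bundle. We consider the subspaces
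$$\NL^r(X)\subset A^r(X)\subset H^{2r}(X,\QQ),$$
where $A^r(X)$ is spanned by all algebraic cycles of codimension $r$, and $\NL^r(X)$ by the classes $\lambda^{r-\dim T}[Z(T)]$ with $0\le \dim T\le r$. The spaces $\NL^r(X)$ form a ring by the excess intersection formula (cf.~\cite{Ku20}).

Maulik and Pandharipande \cite{MP13} conjectured that NL-divisors span the rational Picard group of the moduli space of quasi-polarized K3 surfaces. Li and Tian \cite{LT13} gave a proof in degrees $6$ and $8$ by geometric invariant theory. The general case is due to Bergeron, Li, Millson and Moeglin \cite{BLMM17}, whose theorem gives $\NL^r(X)=A^r(X)$ for $r<(n+1)/3$ and every congruence group $\Gamma$. In arbitrary codimension, Bergeron and Li \cite{BL19} showed that the tautological classes of K3 surfaces and of fourfolds of $K3^{[2]}$-type lie in the NL ring in cohomology. One is thus led to ask whether \emph{every} algebraic class on these moduli spaces comes from Noether--Lefschetz theory. Non-tautological cycles are known on moduli spaces of curves \cite{GP03} and, in the Chow ring, of abelian varieties \cite{COP24}.

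We answer this question negatively for hyperk\"ahler fourfolds. Let $\cF^{(\gamma)}_{2\ell}$ be the $20$-dimensional moduli space of fourfolds of $K3^{[2]}$-type with a primitive quasi-polarization of Beauville--Bogomolov degree $2\ell$ and divisibility $\gamma$. Here $\gamma=1$, or $\gamma=2$ and $\ell\equiv3\pmod 4$.

\begin{theorem}\label{thm:46}
If $\ell=23k^2$ with $k\geq1$, then
$$\dim_\QQ A^{10}(\cF^{(\gamma)}_{2\ell})/\NL^{10}(\cF^{(\gamma)}_{2\ell})\geq 2 .$$
More precisely, $\cF^{(2)}_{46}$ contains the images of three Galois conjugate $10$-dimensional ball quotients, along which $\QQ(\sqrt{-23})$ acts on the primitive second cohomology. No two of them are homologous, and none is homologous to a $\QQ$-cycle defined over the maximal abelian extension $\Qab$ of $\QQ$.
\end{theorem}

The number $23$ is needed only to avoid level structures. Call $V$ \emph{hermitian} if an imaginary quadratic field $E$ acts on it with $(ex,y)=(x,\bar ey)$. Denote by $\Gamma(p)$ the subgroup of $\Gamma$ acting trivially on $L/pL$. Our second result is:

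\begin{theorem}\label{thm:level}
Suppose that $V$ is hermitian and that $n=2r$ with $r\geq2$ even. Then for all sufficiently large primes $p$,
$$\dim_\QQ A^r(\Gamma(p)\backslash\DD)/\NL^r(\Gamma(p)\backslash\DD)\geq \frac{p-13}{12}.$$
\end{theorem}

\begin{corollary}\label{cor:moduli}
In the middle degree, the dimension of $A^r/\NL^r$ is unbounded in each of the following families:
\begin{enumerate}[(i)]
\item the level $p$ covers of any given component of a moduli space of quasi-polarized hyperk\"ahler manifolds of $K3^{[m]}$-type or generalized Kummer type, of dimension $2m\geq4$;
\item the components of the moduli spaces of K3 surfaces quasi-polarized by lattices of rank $12$, or of rank $16$, with no level structure.
\end{enumerate}
\end{corollary}

\begin{remark}
Our cycles have middle dimension. The method therefore says nothing about the $19$-dimensional moduli spaces of quasi-polarized K3 surfaces. We also do not decide whether the new classes remain independent of NL classes on the open locus where the polarization is ample.
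\end{remark}

The closest precedent is in dimension $n=2$. Hilbert modular surfaces can have Tate classes which are not defined over $\Qab$, and hence are not spanned by Hirzebruch--Zagier curves \cite{HLR86}. Murty and Ramakrishnan \cite{MuR87} proved them algebraic by way of the Lefschetz $(1,1)$ theorem, which is not available in higher codimension. When $n$ is even and $\Gamma\subset\SO(V)$ there is also the Euler class of the bundle of primitive $(1,1)$-classes. This is a single class, and it does not descend once $\Gamma$ contains a reflection, as the groups in Theorem~\ref{thm:46} do. The preprint \cite{Mo26} announces a non-special Hodge class in intersection cohomology for $n=26$, without claiming that it is algebraic.

The proofs start from the fact that NL-cycles are defined over $\Qab$, while unitary Shimura subvarieties are defined over ring class fields (for unitary cycles in odd orthogonal Shimura varieties, see \cite{Zh21}). The difficulty is to show that Galois conjugate ball quotients are not homologous in the non-compact space $X$. In \S\ref{sec:cusps} we prove that their boundaries at infinity are homologous. At high level we can then use disjointness and a non-zero self-intersection, an idea going back to Millson and Raghunathan \cite{MiR81}. Without level structure, disjointness is not available, and we compute intersection numbers only modulo $\ZZ_{(23)}$. They then localize at the fourfolds with an automorphism of order $23$. Such fourfolds were discovered by Boissi\`ere, Camere, Mongardi and Sarti \cite{BCMS16}; the role of the class number in counting them appears in \cite{BC23}. No automorphic representation theory is used.

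\section{Noether--Lefschetz cycles and ball quotients}\label{sec:galois}
We begin with a remark on finite covers.

\begin{lemma}\label{lem:cover}
Let $\Gamma'\subset\Gamma$ have finite index and let $\pi:X'\to X$ be the induced map. Then $\pi^*$ embeds $A^r(X)/\NL^r(X)$ into $A^r(X')/\NL^r(X')$.
\end{lemma}
\begin{proof}
Both $\pi^*$ and $\pi_*$ preserve algebraic classes and NL classes, and $\pi_*\pi^*$ is multiplication by $\deg\pi$.
\end{proof}

\subsection{Set up}
From now on $n=2r\geq4$ and $V$ is hermitian over a field $E\subset\CC$. The centralizer $H\subset\SO(V)$ of $E$ is a unitary group of signature $(1,r)$. Let $V_+\subset V_\CC$ be the maximal isotropic subspace on which $E$ acts through the given embedding. Then $\BB=\DD^\pm\cap\PP(V_+)$ is a complex $r$-ball. Conjugating the embedding if necessary, we have $\BB\subset\DD$.

Let $K\subset\Or(L\otimes\widehat\ZZ)$ be an open subgroup. Put $K_H=K\cap H(\Af)$, and $K_h=hKh^{-1}$ for $h\in H(\Af)$. There is a finite morphism
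$$j:Y_K=H(\QQ)\backslash\BB\times H(\Af)/K_H\longrightarrow X_K=\Or(V)\backslash\DD^\pm\times\Or(V\otimes\Af)/K .$$
Write $\varphi_h:\DD\to X_K$ for the map $x\mapsto[x,h]$. We work on the component
$$X=\varphi_1(\DD)=\Gamma\backslash\DD,\qquad\Gamma=\Or^+(V)\cap K .$$
Let $E^1$ and $\AEf^1$ be the groups of elements and of finite id\`eles of norm one. The determinant identifies the set of components of $Y_K$ with the finite group
$$\cC=E^1\backslash\AEf^1/\det K_H$$
(see \cite[\S5]{Mi05}). Denote by $Y_a$ the component indexed by $a\in\cC$, and by $[Y_a]$ the push-forward of its fundamental class under $j$.

As $V$ is indefinite of dimension at least $6$, it is isotropic. So we can fix an $E$-linear decomposition
$$V=I\oplus W\oplus I',$$
where $I$ and $I'$ are isotropic $E$-lines and $W=(I\oplus I')^\perp$ is negative definite. Regard $I$ as a plane over $\QQ$. We embed $\SL(I)\cong\SL_2$ in $\SO(V)$, letting it act dually on $I'$ and trivially on $W$. For $t\in\AEf^1$, let $\mu(t)$ act by $t$ on $I\oplus I'$ and trivially on $W$. The argument rests on the fact that this element belongs to both subgroups:
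$$\mu(t)\in H(\Af)\cap\SL(I)(\Af),\qquad {\det}_E\,\mu(t)=t^2 .$$
By strong approximation for $\SL_2$, for any $h\in H(\Af)$ we can write
\begin{equation}\label{eq:approx}
\mu(t)=g k,\qquad g\in\SL(I)(\QQ),\quad k\in\SL(I)(\Af)\cap K_h ,
\end{equation}
and then
\begin{equation}\label{eq:transport}
\varphi_{\mu(t)h}=\varphi_h\circ g^{-1},\qquad K_{\mu(t)h}=gK_hg^{-1}.
\end{equation}
Taking $h=1$, we see that $j(Y_a)\subset X$ for all $a$ in the subgroup of squares $\cC^2$.

\subsection{The Galois action}
We use the following facts about canonical models (\cite{De71}, \cite[\S\S12--14]{Mi05}). They are functorial in the Shimura datum, and their geometric components are defined over the maximal abelian extension of the reflex field. The reflex field is $\QQ$ for an orthogonal group of signature $(2,i)$ with $i\geq1$, and it is $E$ for $(H,\BB)$. The Artin symbol of $s\in\AEf^\times$ acts on $\cC$ as translation by $(s/\bar s)^{\pm1}$, with a sign depending only on conventions.

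\begin{lemma}\label{lem:galois}
The variety $X$ has a model over $\Qab$ for which every NL-cycle of positive dimension is defined over $\Qab$. For each $b\in\cC^2$ there is $\sigma\in\mathrm{Aut}(\CC/\Qab)$ carrying $Y_a\to X$ to $Y_{ab}\to X$ for all $a\in\cC^2$.
\end{lemma}
\begin{proof}
The quotient $(\Gamma\cap\SO(V))\backslash\DD$ is a component of a Shimura variety for $\SO(V)$, so it is defined over $\Qab$. An element of $\Gamma$ acts on it through an automorphism of the Shimura datum, so $X$ is defined over $\Qab$ as well. The cycle $Z(T)$ is the image of a component of a Shimura variety for $\SO(T^\perp)$. This gives the first assertion.

The map from $Y_K$ to the Shimura variety of $\SO(V)$ is defined over $E$. Let $t\in\AEf^1$. Since $t$ has norm one, its Artin symbol is trivial on $\Qab$. It acts on $\cC$ by $(t/\bar t)^{\pm1}=t^{\pm2}$.
\end{proof}

Homological equivalence can be tested in the \'etale cohomology of a smooth finite cover of $X$. Hence $\mathrm{Aut}(\CC/\Qab)$ acts on $A^r(X)$. It fixes $\lambda$, which is proportional to the canonical class on a neat cover. By Lemma~\ref{lem:galois} it therefore fixes $\NL^r(X)$ pointwise.

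\begin{corollary}\label{cor:criterion}
Let $S\subset\cC^2$ be a subgroup and let $\alpha=\sum_{a\in S}c_a[Y_a]$, where $c_a\in\QQ$ and $\sum c_a=0$. If $\alpha\in\NL^r(X)$, then $\alpha=0$.
\end{corollary}
\begin{proof}
The class $\alpha$ equals each of its conjugates $\sum_a c_a[Y_{ab}]$, $b\in S$, and the sum of these is zero.
\end{proof}

\section{Ball quotients at the Baily--Borel boundary}\label{sec:cusps}
In this section we compare the ends of the varieties $Y_a$ for $a\in\cC^2$.

\subsection{The boundary component of $I$}
Let $P\subset\Or(V)$ be the stabilizer of $I$ and let $N$ be its unipotent radical. This is a Heisenberg group with center $N^0\cong\bigwedge^2_\QQ I$ and with $N/N^0\cong\Hom_\QQ(W,I)$. Choose a $\QQ$-basis $e_1,e_2$ of $I$ and put
$$\tau(\omega)=\frac{(\omega,e_1)}{(\omega,e_2)},\qquad
\rho(\omega)=\frac{(\omega,\bar\omega)}{\mathrm{Im}\big((\omega,e_1)(\bar\omega,e_2)\big)},$$
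the basis being ordered so that $\tau$ takes values in the upper half plane $\HH$. The realization of $\DD$ as a Siegel domain shows that
$$(\tau,\rho):\DD\longrightarrow\HH\times\RR_{>0}$$
is a principal $N(\RR)$-bundle. The group $\SL(I)(\RR)$ acts transitively on $\HH$, preserves $\rho$ and centralizes $N^0$.

Say that a sequence $x_i\in\DD$ \emph{tends to} $\tau_1\in\HH$ if $\tau(x_i)\to\tau_1$ and $\rho(x_i)\to\infty$. We need two standard properties of the Baily--Borel compactification $X_K^*$ \cite{BB66}.
\begin{enumerate}
\item[(B1)] For each $h$ there is a map $\HH\to X_K^*\smallsetminus X_K$ with discrete fibers such that, if $x_i$ tends to $\tau_1$, then $\varphi_h(x_i)$ converges to the image of $\tau_1$.
\item[(B2)] If $x_i$ and $x_i'$ both tend to $\tau_1$ and $\varphi_h(x_i)=\varphi_{h'}(x'_i)$, then for large $i$ the points $x_i$ and $x_i'$ differ by an element of $P(\QQ)$ which fixes $\tau_1$.
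\end{enumerate}

For $h\in H(\Af)$ with $\det h\in\cC^2$, put
$$N_h=N(\QQ)\cap K_h,\qquad G_h=\SL(I)(\QQ)\cap K_h ,$$
and let $\Lambda_h\subset\Hom_\QQ(W,I)$ be the image of $N_h$. By strong approximation for $N$, the image of $N(\Af)\cap K_h$ is $\Lambda_h\otimes\widehat\ZZ$. Each fiber of $N_h\backslash\DD\to\HH\times\RR_{>0}$ is a circle bundle over the torus $\Lambda_h\backslash\Hom_\QQ(W,I)_\RR$. Fix an orientation of $N^0(\RR)$. Taking preimages of cycles in this torus gives a $G_h$-equivariant homomorphism
\begin{equation}\label{eq:gysin}
\textstyle\bigwedge^{n-2}\Lambda_h\longrightarrow H_{n-1}(N_h\backslash N(\RR),\ZZ).
\end{equation}

Let $\Omega\subset X$ be either a finite set or a union of some of the $j(Y_a)$. Its closure meets the Baily--Borel boundary in finitely many points; in the second case this follows from (B1) and the description of the ends below. Their preimage $\Xi_h\subset\HH$ is discrete and $G_h$-invariant. By (B1), if $C\subset\HH\smallsetminus\Xi_h$ is compact and $\rho_0$ is large, then $\varphi_h$ maps the part of $\DD$ over $C\times[\rho_0,\infty)$ into $X\smallsetminus\Omega$. Composing \eqref{eq:gysin} with the map on one such fiber, we get
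$$\kappa_h:\textstyle\bigwedge^{n-2}\Lambda_h\longrightarrow H_{n-1}(X\smallsetminus\Omega,\ZZ).$$
Since $\HH\smallsetminus\Xi_h$ is path connected, $\kappa_h$ does not depend on the fiber. As $\varphi_h$ is $G_h$-invariant, it follows that \emph{$\kappa_h$ is $G_h$-invariant}.

\subsection{The ends of $Y_a$}
Put $P_H=P\cap H$ and $N_H=N\cap H$. The Levi quotient of $P_H$ is $M_H=\mathrm{GL}_E(I)\times\mathrm{U}(W)$. The group $N_H$ contains $N^0$, and
$$N_H/N^0=\Hom_E(W,I)\subset\Hom_\QQ(W,I)$$
is a subspace of dimension $n-2$ over $\QQ$. Since $V_+$ is orthogonal to the line $I_\CC\cap V_+$, the function $\tau$ has a constant value $\tau_0$ on $\BB$. The level sets of $\rho$ in $\BB$ are the $N_H(\RR)$-orbits, that is, the horospheres.

By Witt's theorem $H(\QQ)$ is transitive on isotropic $E$-lines. Hence the ends of $Y_a$ correspond to the finitely many classes
$$h\in P_H(\QQ)\backslash H(\Af)/K_H\quad\text{with}\quad\det h=a\ \text{ in }\cC .$$
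The cross-section of the end $h$ is the quotient of a horosphere by $\Delta_h=P_H(\QQ)\cap K_h$. It has a branched cover by the nilmanifold $(\Delta_h\cap N)\backslash N_H(\RR)$. The degree $f_h$ of this cover is the order of the finite group $\Delta_h/(\Delta_h\cap N)\subset M_H(\QQ)$, taken modulo scalars.

The class of this nilmanifold is the image under \eqref{eq:gysin} of a primitive vector
$$\xi_h\in\textstyle\bigwedge^{n-2}\Lambda_h\ \cap\ \bigwedge^{n-2}_\QQ\Hom_E(W,I).$$
We fix its sign by orienting the horospheres as the boundaries of the sets $\{\rho\le \rho_0\}\subset\BB$.

\begin{proposition}\label{prop:ends}
Let $\cH\subset H(\Af)$ be a set of representatives for the ends of $Y_1$, and let $t\in\AEf^1$. Then $\mu(t)\cH$ is a set of representatives for the ends of $Y_{t^2}$. For $h\in\cH$ we have
$$f_{\mu(t)h}=f_h,\qquad\kappa_{\mu(t)h}(\xi_{\mu(t)h})=\kappa_h(\xi_h).$$
\end{proposition}
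\begin{proof}
By strong approximation for $N_H$, the set of ends of $Y_K$ is also
$$M_H(\QQ)N_H(\Af)\backslash H(\Af)/K_H .$$
The element $\mu(t)$ normalizes $N_H(\Af)$ and is central in $M_H(\Af)$. So left multiplication by $\mu(t)$ permutes this set, and it multiplies determinants by $t^2$. Likewise $\Delta_h/(\Delta_h\cap N)$ is the intersection of $M_H(\QQ)$ with the image of $P_H(\Af)\cap K_h$ in $M_H(\Af)$. This image is unchanged under conjugation by $\mu(t)$, whence $f_{\mu(t)h}=f_h$.

Next, $\mu(t)$ acts on $\Hom_E(W,I)\otimes\Af$ as the scalar $t$. Its determinant over $\Af$ is $(t\bar t)^{r-1}=1$, so
$$\mu(t)\xi_h=\xi_h .$$
As $\Lambda_{\mu(t)h}\otimes\widehat\ZZ=\mu(t)(\Lambda_h\otimes\widehat\ZZ)$, the vector $\xi_h$ is also primitive in $\bigwedge^{n-2}\Lambda_{\mu(t)h}$. Thus $\xi_{\mu(t)h}=\xi_h$. Write $\mu(t)=gk$ as in \eqref{eq:approx}. By \eqref{eq:transport},
$$\kappa_{\mu(t)h}(\xi_{\mu(t)h})=\kappa_h(g^{-1}\xi_h),\qquad\text{and}\qquad g^{-1}\xi_h=k\,\mu(t)^{-1}\xi_h=k\,\xi_h .$$

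Let $Q$ be the group of $G_h$-coinvariants of $\bigwedge^{n-2}\Lambda_h$. By strong approximation, $k$ lies in the closure of $G_h$. So $k\xi_h$ and $\xi_h$ have the same image in $Q\otimes\widehat\ZZ$. The group $Q$ is finitely generated, hence embeds in $Q\otimes\widehat\ZZ$. Therefore $g^{-1}\xi_h$ and $\xi_h$ have the same image in $Q$. Since $\kappa_h$ factors through $Q$, we are done.
\end{proof}

Let $R\subset\QQ$ be a subring in which the integers $f_h$ are invertible. The proposition says that the class
\begin{equation}\label{eq:boundary}
\partial=\sum_{h\in\mu(t)\cH}f_h^{-1}\kappa_h(\xi_h)\ \in\ H_{n-1}(X\smallsetminus\Omega,R)
\end{equation}
does not depend on $t$. We write $Y_a^\circ$ for the compact space obtained from $Y_a$ by cutting off its ends at a large height.

\section{Moduli spaces with level structure}
Here we prove Theorem~\ref{thm:level}, so $r$ is even. Choose $J\in E$ with $JL\subset L$ and $J^2=-D$, where $D$ is a positive integer. Let $p>2\sqrt D$ be a prime which is unramified in $E$. We assume that $L\otimes\ZZ_p$ is stable under $\cO_E$ and is the sum of its intersections with the three summands $I$, $W$, $I'$. This excludes finitely many $p$. Take
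$$K=\ker\big(\Or(L\otimes\widehat\ZZ)\to\mathrm{GL}(L/pL)\big).$$
This group is neat, so $X$ and $Y_K$ are smooth and all $f_h$ equal $1$.

Let $U_p\subset\AEf^1$ be the group of norm one elements of $\cO_E\otimes\ZZ_p$, and let $S\subset\cC^2$ be the image of $\{t^2\mid t\in U_p\}$. Note that $\mu(t)\in\Or(L\otimes\widehat\ZZ)$ for $t\in U_p$. The reduction of $U_p$ modulo $p$ is cyclic of order $p\pm1$. The elements of $\det K_H$ are units congruent to $1$ modulo $p$, and $\cO_E$ has at most six units. Hence
\begin{equation}\label{eq:size}
|S|\geq(p-1)/12 .
\end{equation}

\begin{lemma}\label{lem:embed}
The map $j$ is a closed embedding on $\coprod_{a\in S}Y_a$.
\end{lemma}
\begin{proof}
It is finite and unramified, so we only have to prove injectivity. Suppose that $[b,\mu(t)]$ and $[b',\mu(t')]$ have the same image, where $b,b'\in\BB$ and $t,t'\in U_p$. Then $b'=gb$ for some $g\in\Or(V)\cap\mu(t')K\mu(t)^{-1}$. This element preserves $L$ and commutes with $J$ modulo $p$. Hence
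$$\theta=(g^{-1}Jg-J)/p\in\mathrm{End}(L).$$
Both $J$ and $g^{-1}Jg$ preserve the positive real plane attached to $b$. Change the sign of the form on the orthogonal complement of this plane. For the resulting Euclidean metric, both operators are skew-adjoint of norm $\sqrt D$. So $\theta$ is semisimple and all its eigenvalues have absolute value at most $2\sqrt D/p<1$. Its characteristic polynomial is integral, so $\theta=0$. Thus $g\in H(\QQ)$, and the two points of $Y_K$ coincide.
\end{proof}

We take $\Omega=\bigcup_{a\in S}Y_a\subset X$ and $R=\QQ$. Let $\cN$ denote the normal bundle of $\BB$ in $\DD$, and also that of $Y_a$ in $X$. Let $m_a\in H_{n-1}(X\smallsetminus\Omega,\QQ)$ be the class of a small sphere in a fiber of $\cN$ over $Y_a$.

\begin{proposition}\label{prop:euler}
There are non-zero integers $\epsilon_a$, all of the same sign, such that $\partial=\epsilon_am_a$ for every $a\in S$.
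\end{proposition}
\begin{proof}
Let $u\in\RR_{>0}$ act by $(u,1,u^{-1})$ on $(I\oplus W\oplus I')_\RR$. The group $\mathcal S=\RR_{>0}\ltimes N_H(\RR)$ acts simply transitively on $\BB$ and trivially on $\HH$. Fix $b_0\in\BB$ and a one-parameter subgroup $s_\varepsilon$ of $\SL(I)(\RR)$ which moves $\tau_0$. Define
$$\psi_\varepsilon:\BB\to\DD,\qquad\psi_\varepsilon(qb_0)=qs_\varepsilon b_0\quad(q\in\mathcal S).$$
Then $\tau\circ\psi_\varepsilon=s_\varepsilon\tau_0$ and $\rho\circ\psi_\varepsilon=\rho$. The derivative at $\varepsilon=0$ is therefore a nowhere vanishing $\mathcal S$-invariant section $v$ of $\cN$. It descends to every end of $Y_a$.

We first show that pushing the boundary of $Y_a^\circ$ in the direction of $v$ gives the class $\partial$. At the end $h$, the pushed cross-section lies in the fiber of $N_h\backslash\DD$ over $(s_\varepsilon\tau_0,\rho_0)$, where $\rho_0$ is the height of the cut. There it represents the image of $\xi_h$. So it suffices to check that, for $\rho_0$ large and $\varepsilon\neq0$ small, we can increase $\rho$ from $\rho_0$ to infinity without meeting $\Omega$. If not, there is a sequence $x_i$ tending to $\tau_0$ with $\tau(x_i)\neq\tau_0$ and $\varphi_h(x_i)\in\Omega$. By (B1), a subsequence of the $\varphi_h(x_i)$ runs into one end $h'$ of $\Omega$. Thus $\varphi_h(x_i)=\varphi_{h'}(b_i)$ with $b_i\in\BB$ tending to $\tau_0$. As $\tau(b_i)=\tau_0$, this contradicts (B2).

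Now extend $v$ to a smooth section of $\cN$ over $Y_a^\circ$ with transverse zeros. Removing small balls around the zeros and pushing the rest off $Y_a$, we get $\partial=\epsilon_am_a$. Here $\epsilon_a$ is the Euler number of $\cN$ relative to $v$, which does not depend on $\rho_0$.

By Chern--Weil theory, $\epsilon_a$ is the integral over $Y_a^\circ$ of the top Chern form $c_r(\cN)$ of the invariant metric, plus the integral over the boundary of a transgression form built from $v$. The transgression form is $\mathcal S$-invariant, hence bounded, and the volume of the boundary tends to zero as $\rho_0\to\infty$. Therefore
$$\epsilon_a=\int_{Y_a}c_r(\cN)=c\cdot\mathrm{vol}(Y_a),$$
with a constant $c$ depending only on $\BB\subset\DD$. By Hirzebruch proportionality, $c$ is a non-zero multiple of the same Chern number for the compact duals. These are a linear space $\PP^r$ in a smooth quadric of dimension $2r$. The normal bundle is $\Omega^1_{\PP^r}(2)$, with total Chern class $(1+x)^{r+1}/(1+2x)$ in terms of the hyperplane class $x$. The coefficient of $x^r$ is $(1+(-1)^r)/2=1$. Hence $c\ne0$.
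\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:level}}.
By Lemma~\ref{lem:cover} it is enough to treat the level $p$ subgroup of $\Or^+(L)$, that is, the variety $X$ above. Suppose that $\sum_{a\in S}c_a[Y_a]=0$ in $H^n(X,\QQ)$. The Gysin sequence
$$H^{n-1}(X\smallsetminus\Omega,\QQ)\longrightarrow H^0(\Omega,\QQ)\longrightarrow H^n(X,\QQ)$$
gives a class $\eta$ with $\eta(m_a)=c_a$ for all $a$. By Proposition~\ref{prop:euler}, $\epsilon_ac_a=\eta(\partial)$ does not depend on $a$. So the $c_a$ are all zero or all of the same sign. Consequently the combinations with $\sum c_a=0$ form a subspace of $A^r(X)$ of dimension $|S|-1$. It meets $\NL^r(X)$ trivially by Corollary~\ref{cor:criterion}, and we conclude by \eqref{eq:size}. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor:moduli}}.
Let $U$ be the hyperbolic plane. For a polarization of degree $2\ell$, Witt's theorem shows that $V$ is the rational span of
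$$U^{2}\oplus E_8(-1)^{2}\oplus\langle-2(m-1)\rangle\oplus\langle-2\ell\rangle
\quad\text{or}\quad U^{2}\oplus\langle-2(m+1)\rangle\oplus\langle-2\ell\rangle ,$$
so $r=10$ or $2$. The last two summands form a multiple of the norm form $q$ of an imaginary quadratic field. Over $\QQ$ we have $U^2\cong q\oplus(-q)$, and $E_8\cong\langle1\rangle^8\cong q^{\oplus4}$ by the four squares identity. Thus $V$ is hermitian, and (i) follows.

For (ii), take $L=U^2\oplus A_2(-1)^{i}$ with $i=1$ or $3$. Then $V$ is hermitian and $n=4$ or $8$. The rescaled lattice $L(p)$ has rank at most $10$, so it embeds primitively in the K3 lattice \cite{Ni79}. Its complement $M$ has rank $16$ or $12$. A component of the moduli space of $M$-quasi-polarized K3 surfaces is $\widetilde\Or{}^+(L(p))\backslash\DD$, where the tilde denotes the subgroup acting trivially on the discriminant group \cite{Do96}. That discriminant group contains $p^{-1}L/L$, so $\widetilde\Or{}^+(L(p))$ lies in the level $p$ subgroup of $\Or^+(L)$. Now apply Theorem~\ref{thm:level} and Lemma~\ref{lem:cover}. \qed

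\section{Hyperk\"ahler fourfolds of degree $46$}

\subsection{The period lattice}
By \cite{GHS10,Ma11} we have $\cF_{2\ell}^{(\gamma)}=\widetilde\Or{}^+(L_{2\ell}^{(\gamma)})\backslash\DD$, where
\begin{equation}\label{eq:lattice}
L_{2\ell}^{(\gamma)}=U^2\oplus E_8(-1)^2\oplus B(-1).
\end{equation}
Here $B$ is the order $\ZZ[\sqrt{-\ell}]$ if $\gamma=1$, and $\ZZ[\frac{1+\sqrt{-\ell}}2]$ if $\gamma=2$, with the form $\Tr(x\bar y)$. Put $L=L_{46}^{(2)}$. This is the only even lattice of signature $(2,20)$ and discriminant $23$ \cite{Ni79}. Its discriminant form has no automorphisms besides $\pm1$. Thus, taking $K=\Or(L\otimes\widehat\ZZ)$, we have
$$X=\Or^+(L)\backslash\DD=\cF_{46}^{(2)} .$$

As in \cite{BCMS16}, we realize $L$ as an ideal lattice. Let $\zeta=e^{2\pi i/23}$, let $F=\QQ(\zeta)$, and let $F^+$ be its real subfield. The fields $F$ and $E=\QQ(\sqrt{-23})\subset F$ both have class number $3$ (see \cite{Wa97}). The extension $F/F^+$ is ramified above $23$. So a quadratic extension of $F^+$ unramified at all finite places would give an unramified quadratic extension of $F$, and there is none. Hence the narrow class number of $F^+$ is odd. It follows that
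\begin{equation}\label{eq:units}
\begin{gathered}
\text{the units of $F^+$ realize all sign patterns,}\\
\text{and every totally positive unit is a square.}
\end{gathered}
\end{equation}

Call $\delta\in F^+$ \emph{admissible} if it is positive and its ten other conjugates are negative. For a fractional ideal $\mathfrak a$ of $F$, the form $\Tr_{F/\QQ}(\delta x\bar y)$ on $\mathfrak a$ then has signature $(2,20)$. It is integral of discriminant $23$ if and only if
\begin{equation}\label{eq:ideal}
\delta\,\mathfrak a\,\bar{\mathfrak a}\,\mathfrak d=(1-\zeta),
\end{equation}
where $\mathfrak d=(1-\zeta)^{21}$ is the different. Take $\mathfrak a=\ZZ[\zeta]$ and $\delta=u(1-\zeta)(1-\bar\zeta)/23$ with $u$ an admissible unit. The resulting lattice is even, since $\Tr_{F/\QQ}=2\Tr_{F^+/\QQ}$ on $F^+$ and $\delta$ is integral at $2$. So it is isometric to $L$. We fix this identification. It makes $V$ hermitian over $E$, and the $\zeta$-eigenline of multiplication by $\zeta$ is a point of $\BB$.

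\subsection{Points with an automorphism of order $23$}
Call a point of $X$, or of $Y_K$, \emph{exceptional} if the order of its stabilizer is divisible by $23$. Let $\Sigma\subset X$ be the set of exceptional points, and put $S=\cC^2$.

Suppose that $b\in\DD$ is fixed by an element of $\Or^+(L)$ of order $23$. This element has irreducible characteristic polynomial, so $b$ lies in no proper rational subspace of $V_\CC$. The stabilizer of $b$ thus acts faithfully on the line $b$, and so it is cyclic. It contains $-1$ and has a faithful rational representation of dimension $22$, which forces its order to be $46$. Let $g_b$ be its unique element acting on $b$ by $\zeta$. The eigenvalues of $g_b$ on $T_b\DD=\Hom(b,b^\perp/b)$ are
\begin{equation}\label{eq:weights}
\zeta^{i-1},\qquad i\not\equiv0,\pm1\pmod{23}.
\end{equation}
None of them is $1$. Hence a neighborhood of $x\in\Sigma$ is the cone over a $39$-dimensional lens space $M_x$ with fundamental group $\ZZ/23$.

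\begin{lemma}\label{lem:three}
The group $S$ has order $3$. Each $Y_a$, $a\in S$, has exactly one exceptional point $y_a$. The three points $x_a=j(y_a)$ are distinct and make up $\Sigma$.
\end{lemma}
\begin{proof}
First we show that $|\Sigma|\le3$. For $b$ as above, $g_b$ makes $L$ a $\ZZ[\zeta]$-module. So $L$ is isomorphic to an ideal $\mathfrak a$ with a form $\Tr(\delta x\bar y)$ satisfying \eqref{eq:ideal}. As $b$ is the $\zeta$-eigenline, $\delta$ is admissible. Suppose that two points $b,b'$ give the same ideal class. We may then use the same $\mathfrak a$ for both, and $\delta/\delta'$ is a totally positive unit. By \eqref{eq:units} it equals $w^2$ for a real unit $w$. Multiplication by $w$ yields an isometry of $L$ taking $b$ to $b'$. So $\Sigma$ injects into the class group of $F$.

Next, $j$ is injective on the exceptional points of $\coprod_{a\in S}Y_a$. Let $[b,h]$ be such a point. The element of the stabilizer of its image which acts on $b$ by $\zeta$ lies in $H(\QQ)$; call it $g$. It makes $V$ a line over $\QQ[g]$, so the operator $J=\sqrt{-23}\in E$ belongs to $\QQ[g]$. Looking at the action on $b$, we find
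\begin{equation}\label{eq:gauss}
J=\sum_{i=1}^{22}\Big(\frac i{23}\Big)g^i .
\end{equation}
Suppose that $[b',h']$ is a second exceptional point with the same image, and let $g'$ be the corresponding element. An element of $\Or(V)$ identifying the two points conjugates $g$ to $g'$. By \eqref{eq:gauss} it commutes with $J$, so it lies in $H(\QQ)$, and the two points are equal.

The component $Y_1$ has an exceptional point, given by multiplication by $\zeta$. The orders of stabilizers are Galois invariant, since they can be read off from the fibers of a neat Galois cover of $Y_K$ defined over $E$. By Lemma~\ref{lem:galois}, every $Y_a$ with $a\in S$ has an exceptional point.

Finally, the natural map $\cC\to\mathrm{Cl}(E)\cong\ZZ/3$ sends $s/\bar s$ to the square of the class of $s$. So it is surjective, and remains so on $S=\cC^2$. Thus $|S|\geq3$, and all the assertions follow by counting.
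\end{proof}

\subsection{Intersection numbers modulo $\ZZ_{(23)}$}
Put $R=\ZZ_{(23)}$. The space $X$ is an oriented rational homology manifold, and $X\smallsetminus\Sigma$ is an oriented $R$-homology manifold. A Borel--Moore class $w\in H^{\mathrm{BM}}_{20}(X,R)$ has a local class at each $x\in\Sigma$,
$$w_x\in H_{20}(X,X\smallsetminus\{x\};R)=H_{19}(M_x,R)\cong\ZZ/23 ,$$
and so does an ordinary homology class. The linking form $\lk$ on $H_{19}(M_x,R)$ takes values in $\QQ/R$ and is non-degenerate.

\begin{lemma}\label{lem:link}
For $z\in H_{20}(X,R)$ and $w\in H_{20}^{\mathrm{BM}}(X,R)$, the rational intersection number satisfies
$$z\cdot w\equiv\pm\sum_{x\in\Sigma}\lk(z_x,w_x)\pmod R ,$$
with a sign depending only on conventions.
\end{lemma}
\begin{proof}
Let $X_1$ be the complement of small open cones around the points of $\Sigma$. By Poincar\'e duality over $R$ on $X\smallsetminus\Sigma$, the class $w$ gives an $R$-valued $20$-cocycle $c$ on $X_1$. Its restriction to $M_x$ is dual to $w_x$. Since $M_x$ is a rational homology sphere, this restriction is the coboundary of a rational cochain $\beta_x$, and $H^{20}(X,\QQ)\to H^{20}(X_1,\QQ)$ is an isomorphism. So the rational dual of $w$ on $X$ is represented by $c$ together with the $\beta_x$.

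Write $z$ as an $R$-chain $z_1$ in $X_1$, closed up by the cones over its boundary. Then
$$z\cdot w=c(z_1)\pm\sum_x\beta_x(z_x).$$
The first term lies in $R$, and $\beta_x(z_x)$ modulo $R$ is the linking number by definition.
\end{proof}

\begin{lemma}\label{lem:local}
The local class of $[Y_a]$ at $x_b$ is zero for $b\neq a$. Its local class $u_a$ at $x_a$ is a generator of $H_{19}(M_{x_a},R)$. The element $\lk(u_a,u_a)\in\QQ/R$ has order $23$ and does not depend on $a$.
\end{lemma}
\begin{proof}
The local class at $x\in\Sigma$ is a sum over the points $y\in Y_a$ above $x$. If $y$ is not exceptional, its stabilizer is $\{\pm1\}$. The germ of $j$ at $y$ then factors through $\DD$, so it contributes an element in the image of $H_{19}(S^{39},R)=0$.

At $y_a$, formula \eqref{eq:gauss} shows that $V_+$ is the sum of the eigenlines of $g$ with eigenvalue $\zeta^i$, for $i$ a quadratic residue. So $T_b\BB$ is the sum of the lines in \eqref{eq:weights} for which $i$ is a quadratic residue. By means of the exponential map, the oriented germ of $j$ at $y_a$ is the linear inclusion $T_b\BB/\langle g\rangle\to T_b\DD/\langle g\rangle$. This model is the same for every $a$. Its link is a $19$-dimensional lens subspace, which generates $H_{19}(M_{x_a},R)$ by the usual cell decomposition. The last assertion follows because $\lk$ is non-degenerate.
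\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:46}}.
We apply \S\ref{sec:cusps} with $\Omega=\Sigma$. The $\QQ$-vector spaces $I$ and $W$ have dimension $2$ and $18$, so $M_H(\QQ)$ has no element of order $23$. Hence every $f_h$ is invertible in $R$.

Cut the ends of the $Y_a$ at a large height. Moving the nilmanifolds along a short path in $\HH$ if necessary, we see that the boundary of $Y_a^\circ$ represents the class \eqref{eq:boundary} in $H_{19}(X\smallsetminus\Sigma,R)$. This class is the same for all $a\in S$. So for $a\neq b$ we can close up $j_*Y_a^\circ-j_*Y_b^\circ$ by an $R$-chain in $X\smallsetminus\Sigma$. We obtain a class $z\in H_{20}(X,R)$ with the same local classes as $[Y_a]-[Y_b]$. By Lemmas~\ref{lem:link} and~\ref{lem:local},
$$z\cdot([Y_a]-[Y_b])\equiv\pm2\,\lk(u_a,u_a)\not\equiv0\pmod R .$$
In particular this rational number is not zero. Therefore $[Y_a]\neq[Y_b]$ in $H^{20}(X,\QQ)$.

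By Lemma~\ref{lem:galois} the three classes are conjugate under $\mathrm{Aut}(\CC/\Qab)$. As they are distinct, none is the class of a cycle defined over $\Qab$. The vectors $(c_a)\in\QQ^S$ with $\sum c_a=0$ form an irreducible rational representation of $S\cong\ZZ/3$. The map $(c_a)\mapsto\sum c_a[Y_a]$ is non-zero on it and has $S$-stable kernel, so it is injective there. By Corollary~\ref{cor:criterion}, we get $\dim A^{10}(X)/\NL^{10}(X)\geq2$.

Now let $\ell=23k^2$. The order $B$ in \eqref{eq:lattice} is contained in $\cO_E$, so $L'=L_{2\ell}^{(\gamma)}$ is a sublattice of finite index in $L$. An isometry acting trivially on $L'^\vee/L'$ preserves the subgroup $L/L'$. Hence $\widetilde\Or{}^+(L')\subset\Or^+(L)$, and Lemma~\ref{lem:cover} completes the proof. \qed

\begin{remark}
The same bound holds for manifolds of $K3^{[m]}$-type with $m=e^2+1$, $e\ge1$, and a quasi-polarization of degree $46k^2$ and divisibility $1$. In this case $B=\ZZ e\oplus\ZZ k\sqrt{-23}$. By \cite{Ma11}, an element of the monodromy group acts on $B^\vee/B$ trivially or by $x\mapsto-\bar x$. Both maps preserve $\cO_E/B$, so the monodromy group is again contained in $\Or^+(L)$.
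\end{remark}

\end{document}
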